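\documentclass[onecolumn,12pt,amsmath,amssymb]{revtex4}
\newcommand{\br}{\mathbf r}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\bar M}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Interface Equation for Capillary Rise at Arbitrary Disorder Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study 2D spontaneous capillary rise with surface tension and a quenched
random mobility. Existing linearized interface equations for this problem are
formal expansions to first order in the disorder. We prove that the full
nonlinear sharp interface problem reduces to a linear interface equation at any
finite mobility contrast. The result holds in a wide cell, through the stage of
Washburn flow in which the capillary crossover length passes the cell width.
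With high probability the front exists, is unique, and stays uniformly within
$L^{-1/7}$ of the solution of the linear equation, where $L$ is the width. The
effective noise is proportional to the velocity and is asymptotically Gaussian.
The medium enters the limit through two constants only, the homogenized mobility
and a renormalized noise intensity. We obtain the structure factor and the width
of the front in closed form.
\end{abstract}

\maketitle

\section{Introduction}

A liquid drawn into a disordered medium advances with a front whose shape is set
by surface tension, by mass transport from the reservoir, and by the quenched
heterogeneity that it has swept over \cite{alava}. Because the liquid is
conserved, the front obeys a non-local equation \cite{dube,ganesan}. Much of the
theory of its roughening rests on linearized interface equations (LIEs), which
are obtained by projecting a bulk model onto the front.

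For disorder in the mobility or permeability, such equations were derived by
Hern\'andez-Machado {\it et al.} \cite{hm}, by Paun\'e and Casademunt
\cite{paune}, and by Laurila, Tong, Majaniemi and Ala-Nissila \cite{laurila06}.
We start from the last of these works. For a mobility $M_0(1+\xi(\br))$, and for
wavelengths short compared with the mean height $H$, its 2D result has the form
\begin{equation}\label{old}
\partial_th_k=-\big(|k|\,\partial_tH+\sigma_B|k|^3\big)h_k
+|k|\,\partial_tH\int^{H}dy\,e^{-|k|(H-y)}\xi_k(y).
\end{equation}
Here the noise is normalized to agree with the columnar case of
Ref.~\cite{laurila06}. The derivation drops all terms of order $\xi^2$, $h\xi$
and $h^2$, and gives no estimate of the error. The roughening that this noise
produces was left as an open question.

Less is known beyond weak disorder. Simulations with a random chemical potential
show that the scaling departs from the LIE once the disorder is strong
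\cite{laurila08}. A recent spectral method for rough Hele-Shaw cells keeps the
capillary disorder but uses a uniform permeability \cite{chubynsky}. Rigorous
homogenization theorems for Hele-Shaw flow \cite{kim,pozar,turanova} concern the
mean motion without surface tension. Relaxation with surface tension has been
analyzed in uniform media \cite{cow}. We know of no derivation of an equation for
the fluctuations, with surface tension, that is not an expansion in the disorder.

In this paper we give such a derivation, with an error bound, for the 2D model of
Ref.~\cite{laurila06}. The small parameter is the ratio of the correlation length
of the medium to the capillary crossover length, which decreases as the front
slows down. The height fluctuations are comparable to the correlation length, so
the terms dropped from Eq.~\eqref{old} are not small pointwise. The main task is
to show that they average out, although the front depends on the same disorder
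over which the average is taken.

The paper is organized as follows. Section~\ref{model} defines the model and
states the results. In Sec.~\ref{proj} we project the bulk problem onto an
arbitrary nearly flat front and linearize the force on it. Section~\ref{dyn}
treats the nonlinear dynamics, and Sec.~\ref{noise} the statistics of the noise
and the roughness. The Green's function of the random medium is estimated in the
Appendix, which also states the two results we take from homogenization theory.

\section{Sharp Interface Model with Stochastic Mobility}\label{model}

The liquid fills the region $0<y<H(t)+h(x,t)$. The coordinate $x$ is periodic
with integer period $L$, and $h$ has zero lateral mean. Let $\chi$ be the
indicator function of the liquid. We take as our model the sharp interface form
of the phase field equation of Ref.~\cite{laurila06},
\[
\partial_t\chi=\nabla\cdot M\nabla\mu,\qquad \mu|_{y=0}=0,\qquad
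\mu|_{\rm front}=-\alpha-\sigma\,\partial_x\frac{\partial_xh}{\sqrt{1+(\partial_xh)^2}},
\]
with $\nabla\mu$ square integrable and constants $\alpha,\sigma>0$. The jump of
the phase field has been absorbed in $M$. Let $G$ be the Green's function of
$-\nabla\cdot M\nabla$ with these boundary conditions, and let $\br(x)$ be the
point of the front above $x$. The model is equivalent to
\begin{equation}\label{exact}
\int_0^Ldx'\,G(\br(x),\br(x'))\,\partial_t[H+h(x')]
=\alpha+\sigma\,\partial_x\frac{\partial_xh}{\sqrt{1+(\partial_xh)^2}}.
\end{equation}

The medium is built from a planar Poisson process $\omega$ of unit intensity. The
mobility $M(\br)$ is a fixed function of the points within distance $1$ of $\br$,
as seen from $\br$, and this function is invariant under the symmetries of the
square. We assume
\[
0<M_-\le M\le M_+<\infty,\qquad |\nabla M|\le C .
\]
There is no restriction on $M_+/M_-$. An example is a smoothed field of
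overlapping discs, with one mobility inside and another outside. In the cell we
repeat the points with $0\le x<L$ periodically. The resulting medium is
statistically translation invariant, and it agrees with the planar one away from
the seam $x=0$. We write $\bM$ for the homogenized mobility of the planar medium.

Fourier coefficients are $f_k=L^{-1}\int_0^Lfe^{-ikx}dx$ with $k=2\pi n/L$, and
we also write $f_n$. The crossover length $\ell$ and the effective noise $\Xi$
are defined by
\begin{equation}\label{Xi}
\ell^2=\frac{2\sigma H}{\alpha},\qquad
\Xi(x,H)=-2\bM\int_0^Ldx'\,G(x,H;x',H)-(\text{lateral mean}).
\end{equation}
Thus $\Xi$ comes from a linear problem for a \emph{flat} front in the actual
medium. Let $z$ solve
\begin{equation}\label{LIE}
\frac{dz_k}{dH}=-|k|\,(1+k^2\ell^2)\,z_k+|k|\,\Xi_k(H),\qquad k\neq0 .
\end{equation}
Along Washburn's law $\partial_tH=\bM\alpha/H$ this reads
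\[
\partial_tz_k=-\big(|k|\,\partial_tH+2\bM\sigma|k|^3\big)z_k+|k|\,\partial_tH\;\Xi_k .
\]
Below, $\cH^s$ is the Sobolev space of order $s$ on the circle. By a solution of
Eq.~\eqref{exact} we mean a height $H+h\in L^\infty_t\cH^2$ with time derivative
in $L^\infty_t\cH^{-1/2}\cap L^2_t\cH^1$.

\medskip\noindent{\bf Theorem 1.} {\it There is an $\eta>0$ with the following
property. Put $H_1=L^{2-\eta}$ and $H_2=L^{2+\eta}$. Start Eqs.~\eqref{exact} and
\eqref{LIE} at $H=H_1$ from the profile $h_0(x/L)$, where $h_0\in\cH^3$ is fixed
and has zero mean. Outside an event of probability $O(L^{-p})$ for every $p$,
Eq.~\eqref{exact} has a unique solution until $H$ reaches $H_2$, and throughout
this time}
\begin{equation}\label{main}
\partial_tH=\frac{\bM\alpha}{H}\big[1+O(L^{-1/3})\big],\qquad
\sup_x\big|h(x,t)-z(x,H(t))\big|\le L^{-1/7}.
\end{equation}

\medskip\noindent{\bf Theorem 2.} {\it Fix $\theta>0$ and let $L\to\infty$ with
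$H=\theta L^2$. As a continuous function of $x/L$, the profile $h$ converges in
law to a centered, translation invariant Gaussian field whose Fourier
coefficients have variance $S(k)/L$, where
\begin{equation}\label{Sk}
S(k)=\frac{\Delta}{2|k|\,(1+k^2\ell^2)(2+k^2\ell^2)} .
\end{equation}
The constant $\Delta$ depends only on the law of the medium and is given by
Eq.~\eqref{Delta}. Any finite set of noise modes $\Xi_k(H')$, with $H'-H$ fixed
multiples of $L$, converges in law to
\begin{equation}\label{OU}
\int_{-\infty}^{H'}dy\,e^{-|k|(H'-y)}\zeta_k(y),
\end{equation}
where $\zeta(x,y)$ is Gaussian white noise of intensity $\Delta$. If $M$ is not
constant and adding a Poisson point never lowers it, then $\Delta>0$.}

\medskip
Note that $S(k)/L$ depends only on $n$ and $\theta$, so $h$ is of order one at
these heights. Over the range of Theorem~1 the ratio $\ell/L$ grows from order
$L^{-\eta/2}$ to order $L^{\eta/2}$, which covers the whole crossover. Together
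the theorems say that Eq.~\eqref{old} holds at any contrast, provided that
$\sigma_B$ is taken to be $2\bM\sigma$ and $\xi$ is replaced by $\zeta$.

\section{Projection onto the Front}\label{proj}

\subsection{Bulk estimates}

Put $\eps=1/L$. We write $A\lesssim B$ for $|A|\le CB$. We write $A\prec B$, or
$A=O_\prec(B)$, for $|A|\le CL^{C\eta}B$, where the constant in the exponent does
not depend on $\eta$. This notation absorbs logarithms of $L$. At the end $\eta$
is chosen so small that the finitely many gains by fixed powers of $L$ survive. A
quantity is \emph{negligible} if it is $O(L^{-p})$ for every $p$.

Let $\cS_H$ be the slab $|y-H|\le L^{1+\eta}$, and let
$\Theta(\rho)=(1+\rho)^{-1}+\ln_+(1/\rho)$. The Appendix constructs an event
$\cG$, whose complement has negligible probability, on which the following bounds
hold. For all $H\in[H_1,H_2]$ and all $\br,\br'\in\cS_H$ at distance $\rho$,
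\begin{gather}
|\nabla\nabla'G|\prec\rho^{-2},\qquad|\nabla G|\prec\rho^{-1},\qquad
|(\nabla+\nabla')G|\prec\Theta(\rho),\label{G1}\\
|G-\bar G-C_H|\prec\Theta(\rho),\qquad|C_H|\prec L^{1/2}.\label{G2}
\end{gather}
Here $C_H$ does not depend on $\br,\br'$, and $\bar G$ is the Green's function
for the constant mobility $\bM$. Up to a negligible image term,
\begin{equation}\label{Gbar}
\bM\bar G=\frac{y+y'}{2L}-\frac1{4\pi}
\ln\Big[2\cosh\frac{2\pi(y-y')}L-2\cos\frac{2\pi(x-x')}L\Big].
\end{equation}
Off $\cG$ the bounds \eqref{G1} hold with an extra power of $L$, so that event
contributes negligibly to the averages below. We also use \emph{screening}, which
holds in every realization. The energy of a field that carries no net flux decays
exponentially, on the scale $L$, away from its sources.

By Eq.~\eqref{G2}, $|\Xi|\prec1$ on $\cG$. Since $n^2\prec k^2\ell^2$,
Eq.~\eqref{LIE} gives
\begin{equation}\label{zbound}
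|z_n|\prec n^{-2}.
\end{equation}
We fix $\Lambda=L^{C_0\eta}$ such that $\sup|z|\le\Lambda/2$ on $\cG$.

\subsection{The boundary operator}

From now on functions on the front depend on $X=x/L$. A prime on such a function
denotes $\partial_X$, and $\|\cdot\|_s$ is the $\cH^s$ norm on the unit circle.
We call a front \emph{admissible} if
\begin{equation}\label{adm}
H_1\le H\le H_2,\qquad\|h\|_\infty\le\Lambda,\qquad\|h''\|_0\le L^{5/6}.
\end{equation}
Then $\|h'\|_\infty\le L^{5/6}$, so the true slope is at most $L^{-1/6}$. Also
$\|h'\|_0^2\le\|h\|_0\|h''\|_0\prec L^{5/6}$. The estimates of this section are
unchanged if the bounds on $h$ in \eqref{adm} are relaxed by a factor $C\ln L$.

Let $K$ be the operator with kernel $\cK(X,X')=G(\br(LX),\br(LX'))$, and put
$K(F,\tilde F)=\int\tilde F\,KF\,dX$. We define
\[
R=K(1,1),\qquad\Phi=L\,(K1-R),\qquad\Phi(F)=\int\Phi F\,dX .
\]
The function $\Phi$ is the lateral force per unit velocity. For a flat front
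$\Phi=-\Xi/(2\bM)$.

\medskip\noindent{\bf Lemma 1.} {\it On $\cG$, every admissible front has the
following properties.
\begin{itemize}
\item[(a)] $K(F,F)$ is comparable to $\|F\|_{-1/2}^2$ for $F$ of zero mean, and
$R=\frac{H}{\bM L}[1+O_\prec(L^{-1/2})]$.
\item[(b)] Let $\bar K$ multiply mode $n$ by $1/(2\bM|q|)$, with $q=2\pi n$. For
$F$ of zero mean, and modulo constants, $\|(K-\bar K)F\|_0\prec\eps\|F\|_0$.
\item[(c)] $\|\Phi\|_\infty\prec1$ and $\|\Phi'\|_\infty\prec L$. Hence
$\|\Phi\|_{1/2}\prec L^{1/2}$.
\item[(d)] The first variation of $\cK$ under a vertical displacement $u(X)$ of
the front obeys
\[
\sup_X\int|\delta\cK|\,dX'\prec\eps\|u\|_1,\qquad
\iint|\delta\cK|\,dX\,dX'\prec\eps\big(\|u\|_0+\eps\|u'\|_0\big).
\]
\end{itemize}}

\noindent{\it Proof.} The form $K(F,F)$ is the supremum of
$2\int F\psi|_{\rm front}\,dX-\int M|\nabla\psi|^2$ over $\psi$ vanishing at
$y=0$. A shear with bounded gradient flattens the front, and $M$ lies between two
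constants. The form is therefore comparable to that of a flat front in a uniform
medium, which gives the first part of (a).

By Eqs.~\eqref{G2} and \eqref{Gbar},
\[
\cK=\frac{H}{\bM L}+C_H-\frac{\ln[2-2\cos2\pi(X-X')]}{4\pi\bM}
+\eps\,\frac{h(X)+h(X')}{2\bM}+\mathcal R,
\]
where $|\mathcal R|\prec\Theta(L|X-X'|)+\eps^2[h(X)-h(X')]^2/|X-X'|^2$. Hardy's
inequality gives $\int|\mathcal R|\,dX'\prec\eps+\eps^2\|h'\|_0^2\prec\eps$. The
logarithm is the kernel of $\bar K$. The formula for $R$ and the bound on
$\|\Phi\|_\infty$ follow directly, and (b) follows by Schur's test.

For (d) we write
\[
\delta\cK=u(X')(\partial_y+\partial_{y'})G+[u(X)-u(X')]\,\partial_yG .
\]
By Eq.~\eqref{G1}, the factor multiplying $u(X')$ has integral $O_\prec(\eps)$ in
either variable. The second term is $O_\prec(\eps|u(X)-u(X')|/|X-X'|)$. The
embedding $\cH^1\subset C^{1/2}$ gives the first bound. Splitting the integral at
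$|X-X'|=\eps$ gives the second.

Finally, $\Phi'=L\int(\partial_X+\partial_{X'})\cK\,dX'$. The integrand is
$L(\partial_x+\partial_{x'})G$ plus $\delta\cK$ with $u=h'$. Hence
$\|\Phi'\|_\infty\prec L+\|h'\|_1\prec L$. \hfill$\square$

\subsection{Linearization of the force}

The next lemma takes the place of discarding the terms $h\xi$. It holds for all
admissible fronts at once, so it can be applied to a front that depends on the
medium.

\medskip\noindent{\bf Lemma 2.} {\it Outside an event of negligible probability,
every admissible front satisfies}
\begin{equation}\label{force}
\big|2\bM\Phi_n-h_n+\Xi_n(H)\big|\prec L^{-1/6},\qquad0<|n|\le L .
\end{equation}

\noindent{\it Proof.} Let $F=e^{-2\pi inX}$. For a deterministic front, let $P$
be $\Phi(F)$ minus its value for the flat front at the same height $H$. We must
show that $P$ is close to $h_n/(2\bM)$.

\smallskip{\it Step 1: the mean.} Put $g(x-x',y,y')=\E\,G$. We first show that
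\begin{equation}\label{shift}
(\partial_y+\partial_{y'})g=c_L+\text{negligible},\qquad
Lc_L=1/\bM+O_\prec(L^{-1/2}),
\end{equation}
with one constant $c_L$ for all heights in $[H_1/2,2H_2]$.

Let $G^b$ be the Green's function with the reservoir at $y=-b$, $0\le b\le1$. By
stationarity $\E\,G^b=g(x-x',y+b,y'+b)$. The difference $G^b-G$ is $M$-harmonic
in each argument and carries no flux. By screening and interior regularity, at
these heights it equals a constant $C^b$, up to a term that is negligible
together with its gradient. Thus $(\partial_y+\partial_{y'})g$ changes negligibly
under the shift by $b$, and its integral over $0\le b\le1$ is $\E\,C^1$ up to a
negligible term. This gives the first relation, with $c_L=\E\,C^1$. By
Eq.~\eqref{G2}, the lateral average of $g(\cdot,H,H)$ is
$H/(\bM L)+O_\prec(L^{1/2})$. Comparing $H_1$ with $H_2$ gives the second.

The symmetry of $G$ and the reflection symmetry of the medium give
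$g(x,y,y')=g(x,y',y)$. So $\partial_yg=c_L/2$ at $y=y'$, up to a negligible term.
The first bound in \eqref{G1} then gives
$\partial_yg=c_L/2+O_\prec(|y-y'|/x^2)$. We integrate along the fronts
$H+\lambda h$, $0\le\lambda\le1$, and use Eq.~\eqref{shift}. Up to negligible
terms, the change in $\E\,\cK$ is
\[
\frac{c_L}2\,[h(X)+h(X')]+O_\prec\Big(\eps^2\frac{[h(X)-h(X')]^2}{|X-X'|^2}\Big).
\]
The double integral of the last fraction is at most
$C\|h\|_{1/2}^2\prec L^{5/12}$. Therefore
\begin{equation}\label{mean}
\E\,P=h_n/(2\bM)+O_\prec(L^{-1/2}).
\end{equation}

{\it Step 2: concentration.} Let $\Psi_h[F](\br)=\int_0^LG(\br,\br(x'))F\,dx'$.
For two media $M$ and $\tilde M$ the resolvent identity gives, exactly,
\begin{equation}\label{resolvent}
\Phi(F)-\tilde\Phi(F)=-\eps\int(M-\tilde M)\,\nabla\Psi_h[1]\cdot\nabla\tilde\Psi_h[F].
\end{equation}
Since $F$ has zero mean, the region outside $\cS_H$ contributes negligibly.

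Suppose both media are in $\cG$. Inside $\cS_H$, Eq.~\eqref{G1} shows that both
gradients are $O_\prec(1)$, apart from a logarithmic singularity on the front. It
also shows that, for $|y-H|\ge2\|h\|_\infty+1$ and for the source $F$ or $1$,
\[
|\nabla\Psi_h-\nabla\Psi_0|\prec\int\frac{\|h\|_\infty\,dx'}{(x-x')^2+(y-H)^2}
\prec\frac1{|y-H|}.
\]
Divide the cell into unit squares $Q$, with corners $(x_Q,y_Q)$, and let
$\omega_Q$ be the Poisson points in $Q$. These are independent. Subtracting
Eq.~\eqref{resolvent} for the flat front, we find for $\omega,\tilde\omega\in\cG$
\[
|P(\omega)-P(\tilde\omega)|\le\sum_Q\lambda_Q\,1_{\omega_Q\ne\tilde\omega_Q}
+\text{negligible},\qquad\lambda_Q\prec\frac{\eps}{1+|y_Q-H|}.
\]
The sum runs over the squares within distance $2$ of $\cS_H$. The weights are
deterministic, and $\sum\lambda_Q^2\prec\eps$.

As in Ref.~\cite{combes}, define
$\hat P(\omega)=\inf_{\tilde\omega\in\cG}[P(\tilde\omega)+\sum\lambda_Q1_{\omega_Q\ne\tilde\omega_Q}]$.
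This function changes by at most $\lambda_Q$ when $\omega_Q$ is changed. It
differs negligibly from $P$ on $\cG$, and so does its mean from $\E\,P$.
McDiarmid's inequality \cite{mcdiarmid} now gives
\begin{equation}\label{conc}
\mathbb P\big(|\hat P-\E\hat P|>L^{-1/6}\big)
\le2\exp\Big(-\frac{2L^{-1/3}}{\sum\lambda_Q^2}\Big)\le2\exp(-cL^{2/3-C\eta}).
\end{equation}

{\it Step 3: all fronts.} Given an admissible front, discard its modes with
$|n|>L^{1/2}$. Round $H$ and the remaining coefficients to a grid of spacing
$L^{-3}$. Fourier truncation increases the supremum by at most a factor $C\ln L$,
so the new front obeys the relaxed form of \eqref{adm}. There are at most
$\exp(CL^{1/2}\ln L)$ such fronts. By Eqs.~\eqref{mean} and \eqref{conc} and a
union bound, Eq.~\eqref{force} holds for all of them and all $|n|\le L$, outside
an event of negligible probability.

The displacement $u$ between the original and the new front has
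$\|u\|_0\lesssim L^{5/6}/L=L^{-1/6}$ and $\eps\|u'\|_0\lesssim L^{-1/6}$. By the
second bound of Lemma~1(d), each term in Eq.~\eqref{force} changes by
$O_\prec(L^{-1/6})$. \hfill$\square$

\section{Front Dynamics}\label{dyn}

We now prove Theorem~1. We work on the event where Lemmas 1 and 2 hold, and the
argument is deterministic. Let a dot denote the derivative with respect to
$\tau=\sigma t/L^3$. Put $v=\dot H/L$ and $T(s)=s/\sqrt{1+\eps^2s^2}$.
Equation~\eqref{exact} becomes
\begin{equation}\label{scaled}
K[Lv+\dot h]=\alpha L^2/\sigma+T(h')'.
\end{equation}
Its lateral mean gives
\begin{equation}\label{v}
v=v_0-\eps^2\Phi(\dot h)/R,\qquad v_0=\alpha L/(\sigma R).
\end{equation}
Eliminating $v$, we obtain for every $F$ of zero mean
\begin{equation}\label{weak}
\tilde K(\dot h,F)+v_0\Phi(F)+\int T(h')F'\,dX=0,\qquad
\tilde K=K-\eps^2\,\Phi\otimes\Phi/R .
\end{equation}
By Lemma~1(a,c), $1\prec v_0\prec1$, and the dissipation
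$D=\tilde K(\dot h,\dot h)$ is comparable to $\|\dot h\|_{-1/2}^2$.

We first restrict $h$ and the test functions to the modes $|n|\le N$, with
$N\ge L$ arbitrary. This Galerkin system is an ordinary differential equation
with $C^1$ coefficients, and no bound below depends on $N$. We follow it as long
as the front is admissible and $D\le L^{5/3}$. We show that the bounds on $h$,
$h''$ and $D$ are never reached. On this time interval
$|\Phi(\dot h)|\prec L^{4/3}$, so Eq.~\eqref{v} and Lemma~1(a) give
\begin{equation}\label{vv}
v=\frac{\bM\alpha L^2}{\sigma H}\big[1+O_\prec(L^{-1/2})\big].
\end{equation}
This is the first claim in Eq.~\eqref{main}.

\subsection{Energy and dissipation}

We use the energy, the dissipation and its time derivative, as is done for a
uniform medium in Ref.~\cite{cow}. A \emph{window} is a $\tau$ interval of length
at most $2$.

Take $F=\dot h$ in Eq.~\eqref{weak}, and let
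$\mathcal E=\eps^{-2}\int(\sqrt{1+\eps^2h'^2}-1)\,dX$. Then
$\dot{\mathcal E}+D=-v_0\Phi(\dot h)$, and the right side is
$O_\prec(L^{1/2}D^{1/2})$. Since $0\le\mathcal E\le\|h'\|_0^2\prec L^{5/6}$,
\begin{equation}\label{intD}
\int_{\rm window}D\,d\tau\prec L .
\end{equation}
Equation~\eqref{weak} at $\tau=0$, together with $h_0\in\cH^3$, gives
$D(0)\prec L$.

Next we differentiate Eq.~\eqref{weak} in time and then set $F=\dot h$:
\[
\tfrac12\dot D+\int\frac{(\dot h')^2\,dX}{(1+\eps^2h'^2)^{3/2}}
=-\tfrac12\dot{\tilde K}(\dot h,\dot h)-\int\dot h\,\partial_\tau(v_0\Phi)\,dX .
\]
Apply Lemma~1(d) with $u=Lv+\dot h$, and put $B=1+\eps\|\dot h\|_1$. Then
$|\dot R|\prec B$ and $\|\dot\Phi\|_\infty\prec LB$, and $\dot K$ has norm
$O_\prec(B)$ on $L^2$. It follows that $\dot{\tilde K}$ has norm $O_\prec(B)$ and
that $\|\partial_\tau(v_0\Phi)\|_0\prec LB$. The right side above is therefore
\[
O_\prec\big((1+\eps\|\dot h\|_1)(\|\dot h\|_0^2+L\|\dot h\|_0)\big).
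\]
We insert the interpolation inequality
\begin{equation}\label{interp}
\|f\|_0\le\|f\|_{-1/2}^{2/3}\|f\|_1^{1/3}
\end{equation}
and apply Young's inequality. Up to a small multiple of $\|\dot h\|_1^2$, the
terms $\|\dot h\|_0^2$ and $\|\dot h\|_1\|\dot h\|_0$ are $O_\prec(D)$. The term
$L\|\dot h\|_0$ is $O_\prec(L^{6/5}D^{2/5})$. The term
$\eps\|\dot h\|_1\|\dot h\|_0^2$ is $O_\prec(\eps^6D^4)$, and $\eps^6D^4\le D$
because $D\le L^{5/3}$. Thus
\[
\dot D+c\|\dot h\|_1^2\le CL^{C\eta}\big(D+L^{6/5}D^{2/5}\big).
\]

By Eq.~\eqref{intD} and the bound on $D(0)$, every time is preceded, within one
unit, by a time at which $D\prec L$. We integrate from there and use H\"older's
inequality with Eq.~\eqref{intD}. This gives
\begin{equation}\label{D}
D\prec L^{8/5},\qquad\int_{\rm window}\|\dot h\|_1^2\,d\tau\prec L^{8/5},\qquad
\int_{\rm window}\|\dot h\|_0^2\,d\tau\prec L^{6/5}.
\end{equation}
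The third bound follows from the second, with Eqs.~\eqref{intD} and
\eqref{interp}. Finally, the choice $F=-h''$ in Eq.~\eqref{weak} gives
$\|h''\|_0\prec D^{1/2}+\|\Phi\|_0\prec L^{4/5}$. Since $4/5<5/6$, the bounds on
$D$ and $h''$ are not reached.

\subsection{Comparison with the linear equation}

Take mode $n$ of Eq.~\eqref{scaled}, with $0<|n|\le L$ and $q=2\pi n$. By Lemma~2,
\begin{equation}\label{mode}
\dot h_n=-(v|q|+2\bM|q|^3)h_n+v|q|\,\Xi_n+|q|(f_n+r_n).
\end{equation}
Here $r=-2\bM(K-\bar K)\dot h$ with its mean removed. By Lemma~1(b) and
Eq.~\eqref{D}, $\int_{\rm window}\|r\|_0^2\,d\tau\prec L^{-4/5}$. The term $f_n$
contains the error in Eq.~\eqref{force} and the nonlinear part of the curvature.
Since $\int|T(h')-h'|\,dX\le\eps^2\|h'\|_\infty\|h'\|_0^2\prec L^{-1/3}$,
\begin{equation}\label{f}
|f_n|\prec L^{-1/6}+|n|L^{-1/3}.
\end{equation}

In the time $\tau$, the function $z_n(H(\tau))$ obeys Eq.~\eqref{mode} without
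$f$ and $r$, and with $2\bM$ replaced by $v\ell^2\eps^2$. By Eq.~\eqref{vv} these
two coefficients differ by $O_\prec(L^{-1/2})$. By Eq.~\eqref{zbound} the
resulting error can be included in $f_n$. The difference $e_n=h_n-z_n$ vanishes
initially and is damped at a rate of at least $2\bM|q|^3$. Hence
\[
|e_n(\tau)|\le|q|\int_0^\tau ds\,e^{-2\bM|q|^3s}\,(|f_n|+|r_n|)(\tau-s).
\]

We sum over $0<|n|\le L$. By Eq.~\eqref{f}, the terms with $f$ contribute
$O_\prec(L^{-1/6})$. For the terms with $r$, the Cauchy--Schwarz inequality in
$n$ leaves $\|r(\tau-s)\|_0$ times the kernel
\[
\Big(\sum_{0<|n|\le L}q^2e^{-4\bM|q|^3s}\Big)^{1/2}
\lesssim\min(s^{-1/2},L^{3/2})\,e^{-cs}.
\]
Its square integral is $O(\ln L)$, and it decays exponentially from one window to
the next. These terms thus contribute $O_\prec(L^{-2/5})$. The modes $|n|>L$ of
$h$ and $z$ sum to $O_\prec(L^{-2/3})$, by Eqs.~\eqref{adm} and \eqref{zbound}.
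Altogether
\[
\|h-z\|_\infty\prec L^{-1/6}.
\]
For small $\eta$ this is the second claim in Eq.~\eqref{main}. It also gives
$\|h\|_\infty<\Lambda$. The Galerkin solution therefore continues until $H=H_2$.

\subsection{Existence and uniqueness}

Fix $L$ and let $N\to\infty$. By the bounds just proved, a subsequence of $H$,
$h$ and $h'$ converges uniformly, and the velocities converge weakly in $L^2$.
The kernels $\cK$ have a logarithmic singularity and converge in $L^2$. The limit
solves Eq.~\eqref{scaled} and inherits all the bounds.

Let $Y_1$ and $Y_2$ be the total heights of two solutions with the same initial
value, and put $u=Y_1-Y_2$. With constants depending on $L$, Lemma~1(d) holds for
any $\cH^2$ graph above the reservoir, and $K_1(u,u)$ is comparable to
$\|u\|_{-1/2}^2$. Testing the difference of the two equations with $u$ gives
\[
\partial_\tau K_1(u,u)+c\|u'\|_0^2
\le C\|\dot Y_1\|_1\|u\|_0^2+C\|\dot Y_2\|_0\|u\|_1\|u\|_0 .
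\]
By Eq.~\eqref{interp} and Young's inequality,
\[
\partial_\tau K_1(u,u)\le C\big(1+\|\dot Y_1\|_1^{3/2}+\|\dot Y_2\|_0^3\big)K_1(u,u).
\]
The bracket is integrable in time, again by Eq.~\eqref{interp}. So $u=0$, and
Theorem~1 is proved.

\section{Effective Noise and Roughness}\label{noise}

To prove Theorem~2 we use the martingale method of Biskup, Salvi and Wolff
\cite{bsw}. The outcome is a version, for line sources, of the white noise
description of fluctuations in linear homogenization \cite{gu,dgo}.

\subsection{Gaussian limit}

Order the unit squares of the plane by rows, and from left to right within a row.
Let $\mathcal F_Q$ be generated by the points in the squares up to and including
$Q$, and $\mathcal F_Q^-$ by those strictly before $Q$. A superscript $Q$ means
that $\omega_Q$ has been replaced by an independent copy. Write
$\Pi_Q=\E[\,\cdot\,|\mathcal F_Q]-\E[\,\cdot\,|\mathcal F_Q^-]$. With the planar
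correctors $\phi_x,\phi_y$ of the Appendix, define
\begin{equation}\label{Delta}
\begin{gathered}
\nu_j(Q)=\int(M-M^Q)\,(\be_y+\nabla\phi_y)\cdot(\be_j+\nabla\phi_j^Q),\qquad
m_j(Q)=\Pi_Q\,\nu_j(Q)/\bM,\\
\Delta=\E\,[m_x(Q)^2+m_y(Q)^2].
\end{gathered}
\end{equation}
The $m_j(Q)$ form a stationary ergodic field of martingale differences with all
moments finite. We claim that, uniformly for $0<|n|\le L^{1/2}$ and
$H\in[H_1,H_2]$,
\begin{equation}\label{repr}
\Xi_k(H)=\eps\sum_{Q:\,y_Q<H}e^{-ikx_Q-|k|(H-y_Q)}
\big[m_y(Q)-i\,{\rm sgn}(k)\,m_x(Q)\big]+O_\prec(L^{-1/4}).
\end{equation}
The sum runs over the squares of the cell, and the error is measured in root mean
square.

Translation invariance gives $\E\,\Xi_k=0$, so
$\Xi_k=\sum_Q\Pi_Q(\Xi_k-\Xi_k^Q)$. By Eq.~\eqref{resolvent} for the flat front,
with $F=e^{-ikx}$,
\[
\Xi_k-\Xi_k^Q=2\bM\eps\int(M-M^Q)\,\nabla\Psi_0[1]\cdot\nabla\Psi_0^Q[F].
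\]
Let $\bar\Psi$ denote the same potentials for the mobility $\bM$. Up to
negligible terms, $\nabla\bar\Psi[1]$ vanishes above the front, and below it
\[
\nabla\bar\Psi[1]=\frac{\be_y}{\bM},\qquad
\nabla\bar\Psi[F]=\frac{\be_y-i\,{\rm sgn}(k)\,\be_x}{2\bM}\,e^{-ikx-|k|(H-y)}.
\]
We obtain the sum in Eq.~\eqref{repr} by replacing each $\nabla\Psi_0$ with
$(\be_i+\nabla\phi_i)\partial_i\bar\Psi$ and evaluating $\partial_i\bar\Psi$ at
the corner of $Q$. The $\Pi_Q$ are mutually orthogonal projections. It therefore
suffices to add the mean square errors of the individual squares. There are three
cases.

First, squares with $|y_Q-H|>L^{1+\eta}/2$ contribute negligibly, by screening.

Second, of the other squares, $O_\prec(L^{3/2})$ lie within $3L^{1/2}$ of the
front or the seam. Each has an error $O_\prec(\eps)$, so they contribute
$O_\prec(L^{-1/2})$ to the mean square.

Third, consider a ball of radius $L^{1/2}$ around any remaining square. By
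Eq.~\eqref{G2}, the function $U=\Psi_0-\bar\Psi-\phi_i\partial_i\bar\Psi$ is
within $O_\prec(1)$ of a constant there. By Eq.~\eqref{twoscale} it solves
$-\nabla\cdot M\nabla U=\nabla\cdot\mathbf g$, with
$|\mathbf g|\prec|\nabla^2\bar\Psi|\lesssim L^{-1/2}$. Caccioppoli's inequality
shows that the average of $|\nabla U|^2$ over the concentric ball of half the
radius is $O_\prec(L^{-1})$. The remaining errors, from
$\phi_i\nabla\partial_i\bar\Psi$ and from evaluating at the corner, are
$O_\prec(L^{-1/2})$ pointwise. The resampled medium has the same law, so the same
bounds hold for it in mean square. The $O_\prec(L^2)$ squares of this type
contribute $O_\prec(\eps^2L^2L^{-1})=O_\prec(L^{-1})$. This proves
Eq.~\eqref{repr}.

Now let $H=\theta L^2$. The solution of Eq.~\eqref{LIE} is an integral of
$\Xi_k(H')$ against a kernel that is negligible for $H-H'>L^{1+\eta}$. On the
remaining range, $\gamma=|k|(1+k^2\ell^2)$ is constant up to a relative error
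$O(L^{\eta-1})$. The memory of $h_0$ is negligible. By Eq.~\eqref{repr}, any fixed
real linear combination of modes of $z$ and $\Xi$ is then, up to a vanishing
error, of the form
\[
\eps\sum_Q\mathbf c(\eps x_Q,\eps(y_Q-H))\cdot\mathbf m(Q),
\]
with $\mathbf c$ piecewise continuous and exponentially decaying. The largest term
tends to zero in mean square. The sum of the squared terms converges to a
constant, by the ergodic theorem. These are the hypotheses of the martingale
central limit theorem \cite{mcleish}, so the limit is Gaussian.

Orthogonality of the $m_j(Q)$ for different $Q$ gives the covariance. Modes with
different $|k|$ are asymptotically uncorrelated, and since the $m_j$ are real,
\begin{equation}\label{cov}
\E\,\Xi_k(H')\,\Xi_{-k}(H'')=\frac{\Delta}{2|k|L}\,e^{-|k||H'-H''|}+o(1).
\end{equation}
This is the covariance of Eq.~\eqref{OU}. Integrating it twice against
$|k|e^{-\gamma(H-H')}$ gives
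\[
L\,\E|z_k|^2\simeq\frac{\Delta}{2|k|}\,\frac{k^2}{\gamma(\gamma+|k|)}=S(k).
\]

It remains to pass from single modes to the profile. Equation~\eqref{repr} gives
$\E|\Xi_n|^2\le C$, and hence $\E|z_n|\le Cn^{-2}$, for $|n|\le L^{1/2}$. The
higher modes sum to $O_\prec(L^{-1/2})$ on $\cG$, by Eq.~\eqref{zbound}. So $z$
converges in law in the uniform norm, and by Theorem~1 so does $h$.

Finally we check that $\Delta>0$ in the monotone case. The variable $\nu_y(Q)$
changes sign when $\omega_Q$ and its copy are exchanged, so its mean is zero. The
corrector equations give
\[
\nu_y=\int(M-M^Q)|\be_y+\nabla\phi_y|^2+\int M^Q|\nabla\phi_y^Q-\nabla\phi_y|^2 .
\]
Suppose the copy is empty. Then $M\ge M^Q$, and $M\not\equiv M^Q$ with positive
probability. By unique continuation, $\be_y+\nabla\phi_y\ne0$ almost everywhere.
So $\nu_y$ has a positive mean given that the copy is empty, and a negative mean
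given that $\omega_Q$ is empty. Since
$\bM\,\E[m_y|\omega_Q]=\E[\nu_y|\omega_Q]$, the variable $m_y$ is not zero. This
completes the proof of Theorem~2.

\subsection{Width of the front}

The squared width of the limiting profile is $W^2=L^{-1}\sum_{k\ne0}S(k)$. With
$b=2\pi\ell/L$,
\begin{equation}\label{W}
W^2=\frac{\Delta}{2\pi}\sum_{n\ge1}\frac1{n(1+b^2n^2)(2+b^2n^2)} .
\end{equation}
We use partial fractions and the identity
$\sum_nn^{-1}(1+b^2n^2)^{-1}=\gamma_E+{\rm Re}\,\psi(1+i/b)$, where $\psi$ is the
digamma function and $\gamma_E$ is Euler's constant. The two limits are
\[
W^2\simeq\frac{\Delta}{4\pi}\Big[\ln\frac{L}{2\sqrt2\,\pi\ell}+\gamma_E\Big]
\quad(\ell\ll L),\qquad
W^2\simeq\frac{\Delta}{(2\pi)^5}\Big(\frac L\ell\Big)^4\sum_{n\ge1}n^{-5}
\quad(\ell\gg L).
\]
Above the crossover length $S\sim|k|^{-1}$, and the roughness is logarithmic, as
for the noisy Laplacian fronts of Krug and Meakin \cite{krug}. Below it
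$S\sim|k|^{-5}$, which corresponds to the roughness exponent $2$. Since
$\ell\propto t^{1/4}$, the front becomes smoother as it advances.

\section{Discussion and Conclusions}

We have derived the interface equation for capillary rise with a random mobility
without expanding in the disorder, and with a bound on the error. The velocity
dependence of the noise found in Ref.~\cite{laurila06}, and its exponential
memory kernel, survive at any finite contrast. The same kernel appears in the
weak disorder bulk noise of Ref.~\cite{paune}.

The coefficients do change. The mean mobility is replaced by $\bM$, and the noise
intensity by $\Delta$. If the correctors are dropped from Eq.~\eqref{Delta}, then
$m_x=0$ and $\Delta$ reduces to $\int d\br\,\E\,\xi(0)\xi(\br)$, with
$\xi=(M-\E M)/\bM$. This is the first order value. The term $m_x$ describes the
sideways deflection of the flux and has no counterpart in Eq.~\eqref{old}. At a
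given height the crossover length $\ell$ does not depend on the medium at all.
The shape of the spectrum \eqref{Sk} is therefore the same for all the media
considered here. This differs from disorder in the chemical potential, for which
simulations find scaling that varies with the disorder strength \cite{laurila08}.

The results have definite limits. The exponent $\eta$ is small, and we have not
optimized it or the error exponent. Cells much wider than the window of Theorem~1
allows are not covered, and in particular neither is the shallow regime
$|k|H\lesssim1$ of Ref.~\cite{laurila06}. We have started from the sharp interface
problem, with a uniform $\alpha$ and a mobility that is the same in both phases.
The 3D rough wall problem of Ref.~\cite{laurila06} is not treated.

\appendix
\section{Green's Function of the Random Medium}

We use two results for stationary, uniformly elliptic planar media with a finite
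range of dependence. They are the corrector estimates and the large scale
Lipschitz estimate of Ref.~\cite{akm} (Theorem~4.1 with Sec.~6.1, and
Theorem~3.3); see also Ref.~\cite{go}. Since $\nabla M$ is bounded, interior
Schauder estimates put them in the following pointwise form.

(H1) There are functions $\phi_i$ and antisymmetric matrix fields $\Sigma_i$,
with stationary gradients of zero mean, such that
$M(\be_i+\nabla\phi_i)=\bM\be_i+\nabla\cdot\Sigma_i$. Normalize them to vanish at
the origin. For every $p$, the $L^p(\mathbb P)$ norm of the supremum of
$|\phi_i|+|\Sigma_i|+|\nabla\phi_i|$ over the unit ball at $\br$ is at most
$C_p\ln^{1/2}(2+|\br|)$.

(H2) There is a stationary field $\mathcal Y$, whose supremum over a unit ball has
all moments, with the following property. If $\nabla\cdot M\nabla u=0$ in the ball
$B_\varrho(\br)$, then
$|\nabla u(\br)|\le\mathcal Y(\br)\,\varrho^{-1}\|\nabla u\|_{L^2(B_\varrho(\br))}$.

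The medium in a ball of radius at most $L/4$ has the same law in the cell as in
the plane. So (H2) holds in the cell for these radii. Let $\cG$ be the event that,
at all heights up to $L^3$, this constant $\mathcal Y$ and the fields in (H1) are
bounded by $L^\eta$. Markov's inequality and a union bound show that its
complement has negligible probability. In every realization the Schauder estimate
alone gives (H2) with $\mathcal Y\le CL$.

\smallskip{\it Screening.} Suppose $u$ is $M$-harmonic above a height $y$, with
finite energy, or below $y$, with $u=0$ at the reservoir. Suppose also that it
carries no net flux. Let $I(y)$ be its energy in that region, and let
$\langle u\rangle$ be its lateral mean at height $y$. Poincar\'e's inequality
gives
\[
I(y)=\Big|\int(u-\langle u\rangle)\,M\partial_yu\,dx\Big|\le CL\,|dI/dy| .
\]
So $I$ decays exponentially on the scale $L$. All the energies to which we apply
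this are bounded by a power of $L$. They are therefore negligible at a distance
of order $L^{1+\eta}$.

\smallskip{\it Gradient bounds.} Let $\varrho=\min(\rho,L)/4$. For $\mathbf g$
supported outside $B_\varrho(\br)$, solve
$-\nabla\cdot M\nabla u=\nabla\cdot\mathbf g$. The energy estimate and (H2) give
$|\nabla u(\br)|\prec\varrho^{-1}\|\mathbf g\|_{L^2}$. By duality,
$\nabla\nabla'G(\br,\cdot)$ has $L^2$ norm $O_\prec(\varrho^{-1})$ outside that
ball. Applying (H2) at $\br'$ gives $|\nabla\nabla'G|\prec\varrho^{-2}$. This is
the first bound in \eqref{G1}, because $\rho\prec L$ in the slab.

For a source $\br''$ lying $L^{1+\eta}$ below $\br$, the gradient
$\nabla G(\br,\br'')$ is negligible by screening. We integrate the first bound
along a path from $\br''$ to $\br'$ that stays at distance at least $c\varrho$
from $\br$. This gives the second bound. Both bounds hold equally in a slab of
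twice the thickness.

The third bound follows from the second if $\rho\ge1$. For $\rho<1$, deform the
cell by the flow of a smooth vector field that equals a unit vector $\be$ on
$B_2(\br)$ and vanishes outside $B_3(\br)$. The transformed mobility changes at a
bounded rate, and only in $B_3(\br)$. The resolvent identity gives
\[
|\be\cdot(\nabla+\nabla')G|\lesssim\int_{B_3(\br)}d\bp\,
|\nabla G(\bp,\br)|\,|\nabla G(\bp,\br')|\prec1+\ln(1/\rho).
\]

{\it Comparison with $\bar G$.} We use the two-scale expansion, in the manner of
Avellaneda and Lin \cite{al}. Multiply $\phi_i$ and $\Sigma_i$ by a cutoff that
vanishes near the seam, near $y=0$ and above $y=L^3$, with transition layers of
width $O(1)$. The resulting fields $\hat\phi_i$ and $\hat\Sigma_i$ are periodic.
The defect
$\mathbf b_i=M(\be_i+\nabla\hat\phi_i)-\bM\be_i-\nabla\cdot\hat\Sigma_i$ is
$O_\prec(1)$ on $\cG$, and it vanishes wherever the cutoff is identically one. For
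any smooth $\bar u$, the antisymmetry of $\hat\Sigma_i$ gives
\begin{equation}\label{twoscale}
\nabla\cdot M\nabla(\bar u+\hat\phi_i\partial_i\bar u)
=\bM\nabla^2\bar u+\nabla\cdot\mathbf g,\qquad
\mathbf g=(M\hat\phi_i-\hat\Sigma_i)\nabla\partial_i\bar u+\mathbf b_i\partial_i\bar u .
\end{equation}
Let $u$ and $\bar u$ be the potentials, for $M$ and $\bM$, of a smooth unit source
in the unit ball around $\br'$. By the gradient bound, they differ from
$G(\cdot,\br')$ and $\bar G(\cdot,\br')$ by $O_\prec(\Theta(\rho))$.
Equation~\eqref{twoscale} gives
\[
(u-\bar u-\hat\phi_i\partial_i\bar u)(\br)=-\int d\bp\,\nabla G(\bp,\br)\cdot\mathbf g(\bp),
\]
and $|\hat\phi_i\partial_i\bar u|\prec(1+\rho)^{-1}$. The part of the integral
within $2L^{1+\eta}$ of the height $H$ is bounded, in the sense of $\prec$, by
\[
\int\frac{d\bp}{|\bp-\br|\,(1+|\bp-\br'|)^2}
+\int_{\rm seam\ layer}\frac{d\bp}{|\bp-\br|\,(1+|\bp-\br'|)}\prec\frac1{1+\rho}.
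\]
The part above this region is negligible. Below it, up to negligible terms,
$\mathbf g=\mathbf b_y/(\bM L)$, and by screening $\nabla G(\cdot,\br)$ does not
depend on $\br\in\cS_H$. That part is therefore a constant $C_H$, up to a
negligible term. In this lower region $\|\nabla G\|_{L^2}^2\lesssim H/L\prec L$
and $\|\mathbf b_y\|_{L^2}^2\prec H+L\prec L^2$. Hence $|C_H|\prec L^{1/2}$, which
proves Eq.~\eqref{G2}.

\end{document}
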